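\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{label=\rm{(\roman*)},itemsep=0pt,topsep=2pt}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}[section]
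\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{example*}{Example}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\LARGE\textbf{Rigid local systems with finite monodromy}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
\begin{minipage}{0.82\textwidth}
\small
Schwarz (1873) listed the second-order hypergeometric equations with finite monodromy, and Beukers and Heckman (1989) did the same in every order. We solve the corresponding problem for arbitrary rigid local systems on the punctured projective line, in all sufficiently large ranks. The systems that occur are hypergeometric, or come from a hypergeometric system through a quadratic map, or are projective representations of plane crystallographic groups. The primitive systems, taken over all ranks, form two infinite families together with finitely many further examples.
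\end{minipage}
\end{center}

\section{Introduction}

In this paper a \emph{system} of rank $n$ is a complex local system of rank $n$ on the complement of a finite subset of $\PP^1$. It is given by an $n$-dimensional space $V$ and local monodromies $g_1,\dots,g_r \in \GL(V)$ with $g_1\cdots g_r=1$, which generate the \emph{monodromy group}. We call a point \emph{singular} if its local monodromy is not scalar. A \emph{twist} of $V$ is its tensor product with a system of rank one, and two systems are \emph{equivalent} if they differ by a twist and a M\"obius transformation.

Write $Z(g)$ for the dimension of the centraliser of $g$ in $\End V$. A system is \emph{rigid} if it is irreducible and
\begin{equation}\label{eq:rigid}
Z(g_1)+\dots+Z(g_r)=(r-2)n^2+2.
\end{equation}
By \cite[Theorem~1.1.2]{Katz}, an irreducible system is rigid if and only if it is determined up to isomorphism by the conjugacy classes of the $g_i$.

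Which rigid systems have finite monodromy? Equivalently, which irreducible Fuchsian systems without accessory parameters have only algebraic solutions? In rank two the answer is Schwarz's list \cite{Schwarz}. Katz \cite{Katz} gave an algorithm that constructs every rigid system, and he proved the $p$-curvature conjecture for them. This gives a criterion for finiteness, but not a list. Finiteness has been studied in particular families, such as the Pochhammer systems \cite{Haraoka} and Goursat's systems of rank four \cite{RRV}. In general, Belkale \cite{Belkale} bounded the rank in terms of $r$ and a common multiple $N$ of the orders of the $g_i$, and he answered a question of Katz by showing that the rank is one if $N$ is prime.

The main family for which a list is known is the following. An irreducible system is \emph{hypergeometric} if it is defined on $\PP^1\setminus\{0,c,\infty\}$ and its local monodromies $h_0,h_c,h_\infty$ satisfy $\rk(h_c-1)=1$, that is, $h_c$ is a \emph{pseudo-reflection}. Such a system is rigid, and the eigenspaces of $h_0$ and $h_\infty$ are one-dimensional. It is determined by $c$ and the characteristic polynomials of $h_0$ and $h_\infty^{-1}$, which are coprime. The next statement combines \cite[Theorems~5.3, 5.8 and~7.1]{BH}.

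\begin{theorem*}[Beukers \& Heckman, 1989]
Consider a hypergeometric system of rank $n\geq 9$ with finite monodromy. Up to equivalence, its two polynomials are one of the following pairs:
\begin{enumerate}[label=\rm{(\alph*)}]
\item $(x^{n+1}-1)/(x-1)$ and $(x^a-1)(x^b-1)/(x-1)$, where $a+b=n+1$ and $\gcd(a,b)=1$;
\item $x^n-\alpha\beta$ and $(x^a-\alpha)(x^b-\beta)$, where $a+b=n$, $\gcd(a,b)=1$ and $\alpha,\beta$ are roots of unity;
\item $A(x^d)$ and $B(x^d)$, where $d\geq 2$ and $A,B$ are the polynomials of a hypergeometric system with finite monodromy.
\end{enumerate}
Conversely, every coprime pair of one of these forms gives finite monodromy.
\end{theorem*}

A system is of \emph{symmetric type} if it is equivalent to one in (a). It comes from the deleted permutation module of $S_{n+1}$, and its local monodromies are an $(n+1)$-cycle, a transposition and an element with two cycles.

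A system is of \emph{Euclidean type} if the orders in $\PGL(V)$ of the local monodromies at its singular points are
\[
(2,2,2,2),\qquad (3,3,3),\qquad (2,4,4)\qquad\text{or}\qquad (2,3,6).
\]
Finally, an irreducible system is \emph{primitive} if its monodromy representation is not induced from a proper subgroup.

\begin{example*}
Let $p\equiv 5 \pmod 6$ be prime and let $\omega$ be a primitive cube root of unity. The triangle group $(3,3,3)$ is $\Z[\omega]\rtimes\langle\omega\rangle$. Its reduction modulo $p$ lies in the subgroup $\F_p^2\rtimes\SL_2(p)$ of $\PGL_p(\C)$ that normalises an extraspecial group $p^{1+2}$. Each of the three generators has a trace of absolute value $1$, so $Z(g_i)=(p^2+2)/3$ and the system is rigid. It is primitive, since the group has no subgroup of index $p$.
\end{example*}

Our first theorem says that these two types account for all primitive examples of large rank.

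\begin{theorem}\label{thm:primitive}
Every primitive rigid system of sufficiently large rank with finite monodromy is of symmetric type or of Euclidean type.
\end{theorem}

\begin{corollary}\label{cor:primitive}
Up to twists and simultaneous conjugation, only finitely many tuples of nonscalar matrices define primitive rigid systems with finite monodromy that are of neither symmetric nor Euclidean type.
\end{corollary}

Without primitivity there is a further source of examples. Let $\kappa\colon\PP^1\to\PP^1$ be the map $x\mapsto x+x^{-1}$, and let $\sigma(x)=x^{-1}$.

\begin{example*}
Let $\HH$ be a hypergeometric system of rank $k$ with finite monodromy in which $h_0$ and $h_\infty$ are conjugate. For instance, take the polynomials $x^k-\alpha$ and $x^k-\alpha^{-1}$ for a root of unity $\alpha\neq\pm1$.
\begin{enumerate}
\item If $c\neq\pm1$, then $\sigma^*\HH\not\cong\HH$, so $\kappa_*\HH$ is irreducible of rank $2k$. Its centraliser dimensions are $2k^2$, $2k^2$, $(2k-1)^2+1$ and $4k$, so it is rigid.
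\item If $c=\pm1$, then $\sigma^*\HH\cong\HH$ by rigidity, and $\kappa_*\HH$ is a sum of two rigid systems of rank $k$.
\end{enumerate}
\end{example*}

Our main result is the full classification in large rank.

\begin{theorem}\label{thm:main}
There is an absolute constant $n_0$ with the following property. A rigid system of rank $n\geq n_0$ has a twist with finite monodromy if and only if it is equivalent to one of the following:
\begin{enumerate}
\item a hypergeometric system with finite monodromy;
\item an irreducible constituent of $\kappa_*\HH$, where $\HH$ is a hypergeometric system with finite monodromy in which $h_0$ and $h_\infty$ are conjugate;
\item a system of Euclidean type.
\end{enumerate}
\end{theorem}

For finite monodromy, this removes the dependence on $r$ from Belkale's bound and makes it linear in $N$.

\begin{corollary}\label{cor:main}
The number of singular points of a rigid system with finite monodromy is bounded by an absolute constant. If its rank $n$ is at least $n_0$, then it has at most four singular points, and $n\leq 3N$ whenever $g_i^N=1$ for all $i$.
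\end{corollary}

We do not compute $n_0$, and we do not list the exceptions of smaller rank. The proofs use the classification of finite simple groups. The strategy of comparing \eqref{eq:rigid} with the orders of the local monodromies comes from the work of Guralnick and Thompson on groups of genus zero \cite{GT}.

\section{Preliminaries}

To prove that a statement holds in large degree, we take a sequence of counterexamples and pass freely to subsequences. The symbols $O(\cdot)$ and $o(\cdot)$ refer to this sequence.

\subsection{Rigidity and covers}

Let $G$ be a finite group generated by $g_1,\dots,g_r$ with product $1$, and let $Y\to\PP^1$ be the corresponding Galois cover. For a $\C G$-module $X$, put
\[
\eta(X)=\dim\,(H^1(Y,\C)\otimes X)^G.
\]
This is nonnegative and additive. Let $H\leq G$ and let $U$ be a $\C H$-module. If $Y/H$ has genus $\gamma$, and $h_P$ generates an inertia group at $P\in Y/H$, then the Riemann--Hurwitz formula with coefficients reads
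\begin{equation}\label{eq:RH}
\eta(\Ind_H^G U)=\sum_{P}\codim U^{h_P}+(2\gamma-2)\dim U+2\dim U^H
\end{equation}
(compare \cite{Scott} and \cite[Chapter~1]{Katz}). In particular, an irreducible system $V$ with finite monodromy is rigid if and only if $\eta(\End V)=0$.

Rigidity depends only on the images of the $g_i$ in $\PGL(V)$. Moreover, a tuple with product $1$ in a finite subgroup of $\PGL(V)$ lifts to such a tuple in $\SL(V)$. We may therefore apply our terminology to projective representations. Write $\End_0U$ for the space of endomorphisms of $U$ of trace zero.

\begin{lemma}\label{lem:inherit}
Let $V$ be a rigid projective representation of $G$.
\begin{enumerate}
\item If every irreducible constituent of $X$ occurs in $\End V$, then $\eta(X)=0$.
\item If $V=V_1\otimes V_2$ as projective representations, then $V_1$ is rigid.
\item Let $U$ be an irreducible projective representation of $H\leq G$. Assume either that $\End V$ contains $\Ind_H^G\End U$, or that it contains $\Ind_H^G\End_0U$ and $H$ has nonabelian image in $\PGL(U)$. Then $Y/H$ has genus zero and $U$ is a rigid system on it.
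\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because $\eta$ is nonnegative and additive. Part (ii) follows since $\End V_1\subseteq\End V$. In the first case of (iii), we have $2\gamma=\eta(\Ind_H^G\C)=0$. In the second case, \eqref{eq:RH} for $\End_0U$ gives $\gamma\leq1$. If $\gamma=1$, then every $h_P$ acts trivially on $\End_0U$, so the image of $H$ in $\PGL(U)$ is a quotient of $\Z^2$, contrary to assumption. Thus $\gamma=0$ and $\eta(\Ind_H^G\End U)=0$ in both cases.
\end{proof}

For $g$ of finite order, let $\E_g$ denote the average over $\langle g\rangle$. If $g$ acts on an $n$-dimensional space, put
\[
t(g)=|\tr g|^2/n^2 \qquad\text{and}\qquad z(g)=Z(g)/n^2=\E_g[t].
\]
These depend only on the projective image of $g$, and \eqref{eq:rigid} becomes
\begin{equation}\label{eq:z}
\sum_i\,(1-z(g_i))=2-2/n^2.
\end{equation}
If $g$ is not scalar, then $Z(g)\leq(n-1)^2+1$, so
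\begin{equation}\label{eq:nonscalar}
1-z(g)\geq 1/n.
\end{equation}
Hence a rigid system of rank $n$ with finite monodromy has at most $2n$ singular points.

A \emph{signature} is a sequence $(\nu_1,\dots,\nu_r)$ with entries in $\{1,2,\dots,\infty\}$. Its group is
\[
\langle x_1,\dots,x_r\mid x_1\cdots x_r=1,\ x_i^{\nu_i}=1 \text{ whenever } \nu_i<\infty\rangle.
\]
We recall some standard facts. If $\sum(1-1/\nu_i)<2$, then this group is finite, and it is cyclic, dihedral, $A_4$, $S_4$ or $A_5$. If the sum exceeds $2$, then it is at least $2+1/42$. If the sum equals $2$, then we call the signature \emph{parabolic}, and its group is soluble. Omitting the entries $1$, a parabolic signature is one of the four Euclidean signatures above, or $(2,2,\infty)$, or $(\infty,\infty)$. In the last two cases the group is dihedral or cyclic, and irreducible projective representations of such groups have dimension at most $2$.

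\subsection{Permutations}

For $\pi\in S_m$, let $u(\pi)$ be the proportion of points fixed by $\pi$, and let $\ind\pi$ be $m$ minus the number of cycles of $\pi$. Then $m\,\E_\pi[1-u]=\ind\pi$. Counting orbits on ordered pairs gives
\begin{equation}\label{eq:pairs}
m^2\,\E_\pi[u-u^2]=\sum\,(e+e'-2\gcd(e,e')),
\end{equation}
where the sum is over unordered pairs of distinct cycles, of lengths $e$ and $e'$. A pair with $e\neq e'$ contributes at least $(e+e')/4$. Hence
\begin{equation}\label{eq:semiregular}
\E_\pi[u-u^2]\geq\frac1{4m}\quad\text{unless all cycles of $\pi$ have the same length.}
\end{equation}

Arguments of the following kind appear in the study of covers of small genus by Guralnick and Shareshian \cite{GS} and by Neftin and Zieve \cite{NZ}.

\begin{lemma}\label{lem:perm}
Consider a sequence of tuples $(\pi_1,\dots,\pi_r)$ of nontrivial elements of $S_m$ such that
\[
m\to\infty,\qquad \sum_i\E_{\pi_i}[1-u]\to2,\qquad \sum_i\E_{\pi_i}[u-u^2]=O(1/m).
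\]
After passing to a subsequence, $r$ is constant and there is a parabolic signature $(\nu_i)$ with the following property. If $\nu_i<\infty$, then all but $O(1)$ points lie in $\nu_i$-cycles of $\pi_i$. Moreover, writing $a_i=\ind(\pi_i^{\nu_i})/\nu_i$ for such $i$, for each fixed $j\geq2$ we have
\begin{align}
\E_{\pi_i}[1-u^j]&=1-1/\nu_i+ja_i/m+O(m^{-2}),\label{eq:exp1}\\
\E_{\pi_i}[u-u^j]&\geq(j-1)a_i/m+O(m^{-2}).\label{eq:exp2}
\end{align}
\end{lemma}

\begin{proof}
If all cycles of $\pi_i$ have the same length, then $\E_{\pi_i}[1-u]\geq1/2$. Together with \eqref{eq:semiregular}, this bounds $r$. If $\pi_i$ has $o(m)$ cycles, put $\nu_i=\infty$. Otherwise we may assume that it has at least $\varepsilon m$ cycles of some fixed length $\nu_i$, for a fixed $\varepsilon>0$. By \eqref{eq:pairs}, the cycles of other lengths then have total length $O(1)$. In both cases $\E_{\pi_i}[1-u]\to1-1/\nu_i$, so the signature is parabolic.

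Let $\nu_i<\infty$. The subgroup $\langle\pi_i^{\nu_i}\rangle$ has index $\nu_i$ in $\langle\pi_i\rangle$. On it, $1-u=O(1/m)$, and the average of $1-u$ is $\nu_ia_i/m$. Outside it, $u=O(1/m)$. Both estimates follow.
\end{proof}

\subsection{Alternating groups}

Let $F$ be the permutation module of degree $m$. The \emph{level} of an irreducible $\C A_m$-module is the least $j$ such that it occurs in $F^{\otimes j}$. For fixed $j$ and large $m$, the modules of level $j$ are the restrictions of the Specht modules $S^{(m-j,\lambda)}$, where $\lambda$ is a partition of $j$.

The character $\chi$ of this Specht module is a polynomial, independent of $m$, in the numbers $c_1,c_2,\dots$ of cycles of each length. It has degree $j$ when $c_i$ is given degree $i$, and the coefficient of $c_1^j$ is positive \cite[I.7, Example~14]{Macdonald}.

\begin{lemma}\label{lem:level}
Fix $j\geq4$ and let $m$ be sufficiently large. Let $G$ be $A_m$ or $S_m$, generated by nontrivial elements $\pi_1,\dots,\pi_r$ with product $1$. If $X$ is an irreducible $\C G$-module whose restriction to $A_m$ has a constituent of level $j$, then $\eta(X)>0$.
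\end{lemma}

\begin{proof}
Up to the sign character, $X$ is afforded by a character $\chi$ as above. We claim that there is a constant $K$, depending only on $j$, such that
\begin{equation}\label{eq:poly}
\bigl|\chi/\chi(1)-u^j\bigr|\leq K(1-u)\bigl(u/m+1/m^2\bigr).
\end{equation}
Let $\sum b_ic_1^i$ be the part of the polynomial that involves only $c_1$. Then $\chi(1)=\sum b_im^i$, and this part differs from $u^j\chi(1)$ by $\sum_{i<j}b_im^i(u^i-u^j)$. Any other monomial is a product of $c_1^a$ and $b\geq1$ further variables, where $a+2b\leq j$. Its value is at most $m^{a+b}u^a(1-u)$. Here $a+b\leq j-1$, and if $a=0$ then $b\leq j-2$. This proves \eqref{eq:poly}.

Suppose that $\eta(X)=0$. Put $\Sigma_1=\sum\E_{\pi_i}[1-u]$ and $\Sigma_2=\sum\E_{\pi_i}[u-u^j]$. Since $u(1-u)\leq u-u^j$, equations \eqref{eq:RH} and \eqref{eq:poly} give
\[
2\geq(1-K/m^2)\,\Sigma_1+(1-K/m)\,\Sigma_2.
\]
Also $\Sigma_1\geq2-2/m$, because $\eta(F)\geq0$. Therefore
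\[
\Sigma_2\leq 2/m+O(m^{-2})\qquad\text{and}\qquad \Sigma_1+\Sigma_2\leq2+O(m^{-2}),
\]
and Lemma~\ref{lem:perm} applies.

If every $\nu_i$ is finite, then the second inequality and \eqref{eq:exp1} show that every $a_i$ is zero. Otherwise each finite $\nu_i$ is $1$ or $2$. Then each $a_i$ is an integer, since squares are even permutations. The first inequality and \eqref{eq:exp2} give $3\sum a_i\leq2$, so again every $a_i$ is zero. Thus $G$ is a quotient of the group of a parabolic signature. This is impossible, as $G$ is insoluble.
\end{proof}

\begin{lemma}\label{lem:end}
Let $m$ be sufficiently large and let $W$ be a nontrivial irreducible projective representation of $A_m$ other than the deleted permutation module. Then $\End W$ has a constituent of level $4$, $5$ or $6$.
\end{lemma}

\begin{proof}
Suppose not. Regard $W$ as a module for $2.A_m$, and identify each $3$-cycle with its unique lift of order $3$. Let $L$ be the sum of the irreducible submodules of $\End W$ of level at most $3$. The constituents of $L\otimes L$ have level at most $6$, so $L$ is a subalgebra. It contains the image of each $3$-cycle, since this image is fixed by a subgroup $A_{m-3}$. Hence $L=\End W$.

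Let $y_1,\dots,y_s$ be disjoint $3$-cycles, where $s=\lfloor m/3\rfloor$, and consider weights of the abelian group that they generate. A weight on $F^{\otimes3}$ is nontrivial on at most three of the $y_i$. So any two weights on $W$ differ on at most three of the $y_i$. Elements of $A_m$ can invert any four of the $y_i$, or interchange any two of them with two others. It follows that each weight on $W$ is nontrivial on at most one $y_i$.

In particular, the nonzero space $(y_1-1)W$ is fixed by every $3$-cycle disjoint from $y_1$. These generate the nonsplit extension $2.A_{m-3}$. Therefore $W$ is an $A_m$-module of some level $j\leq3$. Its character polynomial gives $\chi(y_i)/\chi(1)=1-3j/m+O(m^{-2})$, so
\[
\dim\,(y_i-1)W=\bigl(2j/m+O(m^{-2})\bigr)\dim W.
\]
The sum of these $s$ spaces is direct, so $2j/3\leq1$. Hence $j=1$ and $W$ is the deleted permutation module, a contradiction.
\end{proof}

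\begin{proposition}\label{prop:alt}
Let $m$ be sufficiently large. Let $V$ be a rigid system whose projective monodromy group $G$ is finite and has an irreducible minimal normal subgroup $M\cong A_m^\ell$. Then $\ell=1$ and $V$ is of symmetric type.
\end{proposition}

\begin{proof}
An irreducible perfect subgroup of $\PGL(V)$ has trivial centraliser, by Schur's Lemma. So if $\ell=1$, then $G$ is $A_m$ or $S_m$. We treat this case first, writing $\pi_i$ for the nontrivial local monodromies.

By Lemmas~\ref{lem:inherit}, \ref{lem:level} and~\ref{lem:end}, $V$ is projectively the deleted permutation module. Hence $\eta$ vanishes on $F$, $S^2F$ and $\Lambda^2F$. Applying \eqref{eq:RH} to $F$, to $F\otimes F$ and to the virtual module $S^2F-\Lambda^2F$, we obtain
\[
\sum\ind\pi_i=2m-2,\qquad \sum\E_{\pi_i}[1-u^2]=2-4/m^2,\qquad \sum\ind\pi_i^2=2m-4.
\]
The first two equations give $\sum\E_{\pi_i}[u-u^2]=2/m-4/m^2$, so Lemma~\ref{lem:perm} applies. The first and third show that the $\pi_i$ have exactly two cycles of even length in total. So, apart from entries $1$, the signature is $(3,3,3)$ or $(\infty,\infty)$. In the former case \eqref{eq:exp1} shows that every $a_i$ is zero, so $G$ is soluble, which is false.

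Thus we may assume that $\nu_1=\nu_2=\infty$. The cover of degree $m$ has genus zero, so it is given by a rational function $f$. We place the first two branch points at $0$ and $\infty$. Put $a=\sum_{i\geq3}\ind\pi_i$, so that $\pi_1$ and $\pi_2$ have $a+2$ cycles in total. We have $a\geq1$ as $G$ is not cyclic, and $a\leq2$ by \eqref{eq:exp2}.

The lengths of these $a+2$ cycles have no common divisor $d>1$. Indeed, $f$ would otherwise be the $d$th power of a function of degree at least $2$, whereas $G$ is a primitive permutation group. If $a=2$, then \eqref{eq:exp2} and \eqref{eq:semiregular} show that each of $\pi_1,\pi_2$ has all its cycles of equal length. Then $m/2$ or $m/3$ is a common divisor, a contradiction. So $a=1$, and $V$ is of symmetric type.

Now suppose that $\ell\geq2$. Then $V=W_1\otimes\dots\otimes W_\ell$ under $M$, and $G$ permutes the tensor factors transitively. If $H$ is the stabiliser of the first factor, then $\End V$ contains $\Ind_H^G\End_0W_1$. By Lemma~\ref{lem:inherit} and the case $\ell=1$, $W_1$ is a system of symmetric type on $Y/H\cong\PP^1$, of rank $k=m-1$. Let $P_0,P_\infty,P_1$ be its singular points, with local monodromies $h_0,h_\infty,h_1$. Then $h_0$ and $h_\infty$ have coprime projective orders, and
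\[
z(h_0)=z(h_\infty)=1/k,\qquad z(h_1)=1-2/k+2/k^2.
\]

If $g\in G$ moves a tensor factor, then $t(g)\leq k^{-2}$. Otherwise $t(g)$ is the product of its values on the factors. Let $\varphi\colon Y/H\to\PP^1$ be the map of degree $\ell$. For $Q\in\PP^1$, let $g_Q$ be the local monodromy and let $e_Q$ be the least common multiple of the ramification indices $e_P$ above $Q$. For every $P$ above $Q$, we obtain
\begin{equation}\label{eq:tensor}
z(g_Q)\leq 1/e_Q+k^{-2}\qquad\text{and}\qquad z(g_Q)\leq z(h_P)/e_P+k^{-2}.
\end{equation}

Assume first that $\varphi(P_0)\neq\varphi(P_\infty)$. These two points contribute $2-O(1/k)$ to \eqref{eq:z}, so $\varphi$ has no other branch points. Hence $\varphi$ is totally ramified at $P_0$ and $P_\infty$, and $\varphi(P_1)$ is a third point. The left side of \eqref{eq:z} is then at least $2-2/(\ell k)+2/k-O(k^{-2})$. This exceeds $2$, a contradiction.

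Assume now that $\varphi(P_0)=\varphi(P_\infty)=Q_0$. This point contributes $1-O(1/k)$ to \eqref{eq:z}. Hence $\sum_{Q\neq Q_0}(1-1/e_Q)\leq1$, since a larger sum would be at least $7/6$. By the Riemann--Hurwitz formula, the fibre over $Q_0$ is exactly $\{P_0,P_\infty\}$, and there are two other branch points, above which every index is $2$. Two fixed-point-free involutions that generate a transitive group have a product with two cycles of equal length, so $e_{P_0}=e_{P_\infty}$. By coprimality,
\[
z(g_{Q_0})\leq z(h_0)z(h_\infty)+k^{-2}=2k^{-2}.
\]
Applying \eqref{eq:tensor} at the other two branch points and at $P_1$, we find that the left side of \eqref{eq:z} is at least $2+1/k-O(k^{-2})$. This is again a contradiction.
\end{proof}

\subsection{Other minimal normal subgroups}

We need three results on a quasisimple group $L$ of Lie type, of untwisted rank $\rho$ over $\F_q$, and only when $|L|$ is sufficiently large. Let $\chi$ be a nontrivial irreducible character of $L$ and let $x\in L$ be noncentral. There are absolute constants $K_1,K_2>0$ such that
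\begin{enumerate}[label=(L\arabic*)]
\item $|\chi(x)|/\chi(1)\leq\min\{19/20,\ K_1/\sqrt q\}$, by Gluck \cite{Gluck1,Gluck2};
\item $|\chi(x)|/\chi(1)\leq\chi(1)^{-K_2\log|x^L|/\log|L|}$, by Larsen and Tiep \cite[Theorem~A]{LT};
\item $L/Z(L)$ has at most $(6q)^\rho$ conjugacy classes, by Liebeck and Pyber \cite[Theorem~1]{LP}.
\end{enumerate}

In this subsection we consider a sequence of finite groups $G\leq\PGL_n(\C)$ with $n\to\infty$, each having an irreducible minimal normal subgroup $M$. We assume that $M$ is abelian, or that $M\cong T^\ell$ where the nonabelian simple group $T$ is either fixed or of Lie type. Note that $|M|\geq n^2$.

\begin{lemma}\label{lem:character}
After passing to a subsequence, the following hold.
\begin{enumerate}
\item $C_G(M)=Z(M)$.
\item There is a constant $\theta<1$ such that $t(g)\leq\theta$ for all $1\neq g\in G$. If $M$ is an abelian $p$-group, then $t(g)\leq1/p$.
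\item If $t(g)$ is bounded away from zero, then $|M:C_M(g)|=|M|^{o(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Schur's Lemma, the average of the $M$-conjugates of a lift of $g$ is scalar. This gives the classical identity
\[
t(g)=\frac1{n|M|}\sum_{y\in M}\tr\,[g,y],
\]
where the commutators are computed with lifts. The map $y\mapsto[g,y]\in M$ takes each of its $|M:C_M(g)|$ values equally often. So if $B_\varepsilon=\{x\in M\mid t(x)>\varepsilon^2\}$, where $0\leq\varepsilon<1$, then
\begin{equation}\label{eq:commutator}
t(g)\leq\varepsilon+(1-\varepsilon)\,\frac{|B_\varepsilon|}{|M:C_M(g)|}.
\end{equation}

Let $M$ be an abelian $p$-group. Commutators of lifts define a pairing $M\times M\to\C^\times$, which is nondegenerate by irreducibility. Hence $t$ vanishes on $M\setminus\{1\}$. An element of $C_G(M)$ has the same scalar commutators with $M$ as some element of $M$, so (i) follows from Schur's Lemma. Parts (ii) and (iii) follow from \eqref{eq:commutator} with $\varepsilon=0$.

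Let $M\cong T^\ell$. Then $C_G(M)=1$, as $M$ is perfect and irreducible. The representation of $M$ is a tensor product of $\ell$ nontrivial irreducible projective representations of $T$ of the same dimension $k$. By (L1), each nontrivial coordinate of $x\in M$ contributes a factor at most $\varepsilon_0^2$ to $t(x)$, for some constant $\varepsilon_0<1$. Thus $B_{\varepsilon_0}=\{1\}$, and \eqref{eq:commutator} gives (ii).

For (iii), it suffices to show that $|B_\varepsilon|=|M|^{o(1)}$ for each fixed $\varepsilon>0$. The elements of $B_\varepsilon$ have $O(1)$ nontrivial coordinates, so this holds if $\ell\to\infty$. Otherwise we may assume that $\ell$ is fixed, $k\to\infty$ and $T$ is of Lie type. If $q\to\infty$, then $B_\varepsilon=\{1\}$ eventually, by (L1). If $q$ is bounded, then $T$ has $|T|^{o(1)}$ classes by (L3). By (L2), each coordinate of an element of $B_\varepsilon$ lies in a class of size $|T|^{o(1)}$, and the result follows.
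\end{proof}

\begin{proposition}\label{prop:other}
If each $G$ in the sequence is the projective monodromy group of a rigid system, then all but finitely many of these systems are of Euclidean type.
\end{proposition}

\begin{proof}
Suppose that none is of Euclidean type, and let $g_1,\dots,g_r\in G$ be the nontrivial local monodromies. By Lemma~\ref{lem:character}, $z(g_i)\leq(1+\theta)/2$, so we may assume that $r$ is constant. Each $G$ is a quotient of $\Gamma=\langle x_1,\dots,x_r\mid x_1\cdots x_r=1\rangle$. By a diagonal argument, we may assume that
\[
\lambda(w)=\lim\frac{\log|M:C_M(w)|}{\log|M|}
\]
exists for every $w\in\Gamma$. The function $\lambda$ is subadditive, and invariant under conjugation and inversion. So $\Gamma_0=\{w\mid\lambda(w)=0\}$ is a normal subgroup. By Lemma~\ref{lem:character}(iii), $t(w)\to0$ for $w\notin\Gamma_0$.

Let $\nu_i$ be the order of $x_i$ in $\Gamma/\Gamma_0$. For any $d\geq1$, considering the eigenvalues of $g_i$ on $\End V$ gives
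\[
z(g_i)\leq\frac1{d^2}\sum_{0\leq a,b<d}t(g_i^{a-b}).
\]
Taking $d=\nu_i$, or $d$ arbitrarily large if $\nu_i=\infty$, we get $\limsup z(g_i)\leq1/\nu_i$. If $\nu_i<\infty$ and $g_i^{\nu_i}\neq1$ along a subsequence, then taking $d=2\nu_i$ improves the bound to $(1+\theta)/(2\nu_i)$ along that subsequence.

By \eqref{eq:z}, it follows that $\sum(1-1/\nu_i)\leq2$. If equality holds, then eventually $g_i$ has order exactly $\nu_i$ whenever $\nu_i<\infty$. Since $n>2$, the system is then of Euclidean type, contrary to assumption.

Hence $\sum(1-1/\nu_i)<2$. So $\Gamma/\Gamma_0$ is finite and $\Gamma_0$ is finitely generated. The image $G_0$ of $\Gamma_0$ in $G$ therefore has bounded index, and $|M:C_M(G_0)|=|M|^{o(1)}$. As $M$ is a minimal normal subgroup, $G_0$ centralises $M$. By Lemma~\ref{lem:character}(i), $M$ is an abelian $p$-group of bounded index. Its rank is then bounded, so $p\to\infty$.

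Now $1-z(g_i)\geq(1-1/|g_i|)(1-1/p)$ by Lemma~\ref{lem:character}(ii). So $\sum(1-1/|g_i|)<2+1/42$ eventually, and hence this sum is at most $2$. If it is less than $2$, then $n$ is bounded. If it equals $2$, then the system is of Euclidean type. Both are contradictions.
\end{proof}

\subsection{Induced systems}\label{ss:induced}

Let $V$ be a rigid system with finite monodromy group $G\leq\GL(V)$. Suppose that $V=\Ind_H^GU$, where $|G:H|=m$ and $\dim U=k$. Thus $V$ is a direct sum of $m$ blocks permuted by $G$, and $\End V$ contains $\Ind_H^G\End U$. By Lemma~\ref{lem:inherit}, $Y/H\cong\PP^1$ and $U$ is rigid.

Let $f\colon Y/H\to\PP^1$ be the map of degree $m$. The points $P$ above $Q\in\PP^1$ correspond to the cycles of $g_Q$ on the blocks. If the cycle has length $e_P$, then the local monodromy $h_P$ of $U$ is the restriction of $g_Q^{e_P}$ to a block in the cycle.

We use the $\ell^2$-norm on finitely supported functions on $\C^\times$. For a matrix $g$ of finite order, let $\mu_g(\zeta)$ be the multiplicity of the eigenvalue $\zeta$, so that $\|\mu_g\|^2=Z(g)$. Define
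\[
\mu_P(\zeta)=\frac{\mu_{h_P}(\zeta^{e_P})}{e_P}\qquad\text{and}\qquad
\Delta(Q)=\sum_{f(P)=Q}e_P\,\Bigl\|\mu_P-\frac{\mu_{g_Q}}m\Bigr\|^2.
\]
Then $\mu_{g_Q}=\sum e_P\mu_P$ and $e_P\|\mu_P\|^2=Z(h_P)$.

\begin{lemma}\label{lem:variance}
We have $\sum_Q\Delta(Q)=2-2/m$.
\end{lemma}

\begin{proof}
Expanding the square gives $\Delta(Q)=\sum_PZ(h_P)-Z(g_Q)/m$. By the Riemann--Hurwitz formula, there are $(r-2)m+2$ points above the $r$ punctures. Rigidity of $U$ and of $V$ now gives
\[
\sum_PZ(h_P)=(r-2)mk^2+2\qquad\text{and}\qquad\sum_QZ(g_Q)=(r-2)m^2k^2+2.\qedhere
\]
\end{proof}

We record two estimates. If $P$ and $P'$ are distinct points above $Q$ with $e_P\leq e_{P'}$, then their two terms in $\Delta(Q)$ have sum at least
\begin{equation}\label{eq:two}
\tfrac12\,e_P\,\|\mu_P-\mu_{P'}\|^2.
\end{equation}
Let $R_e$ be the group of $e$th roots of unity. For a coset $S$ of some $R_e$, let $\omega_S$ be the indicator function of $S$ divided by $|S|$. If $S\neq S'$ and $|S|\leq|S'|$, then $|S\cap S'|\leq\min\{|S|,|S'|/2\}$, so
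\begin{equation}\label{eq:cosets}
\|\omega_S-\omega_{S'}\|^2=\frac{|S|+|S'|-2|S\cap S'|}{|S||S'|}\geq\frac1{2|S|}.
\end{equation}
If $k=1$, then each $\mu_P$ has the form $\omega_S$ with $|S|=e_P$. So in that case
\begin{equation}\label{eq:gap}
\Delta(Q)=0\qquad\text{or}\qquad\Delta(Q)\geq1/4.
\end{equation}

\begin{lemma}\label{lem:common}
In a hypergeometric system of type \textup{(a)} or \textup{(b)}, any scalar multiples of $h_0$ and $h_\infty$ have at most two eigenvalues in common.
\end{lemma}

\begin{proof}
One spectrum lies in a coset of $R_{a+b}$. The other lies in the union of a coset of $R_a$ and a coset of $R_b$, and $a+b$ is coprime to both $a$ and $b$.
\end{proof}

\section{Proofs}

The first proof begins with a standard use of Clifford's theorem, which reduces to groups whose nontrivial normal subgroups are all irreducible. For similar reductions, see Feit and Tits \cite{FT} and Harper and Liebeck \cite{HL}.

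\begin{proof}[{\bf Proof of Theorem~\ref{thm:primitive}}]
By the classification of finite simple groups and Propositions~\ref{prop:alt} and~\ref{prop:other}, there is a constant $k_0>12$ with the following property. A rigid system of rank at least $k_0$ is of symmetric or Euclidean type whenever its projective monodromy group is finite and has an irreducible minimal normal subgroup.

Let $V$ be primitive and rigid, with finite projective monodromy group $G$ and nontrivial local monodromies $g_1,\dots,g_r\in G$. Suppose that a nontrivial normal subgroup of $G$ is reducible. By primitivity its preimage in $\GL(V)$ acts homogeneously. So $V$ is a tensor product of two projective representations of dimension greater than one \cite[Theorem~3]{Clifford}, and both are primitive. Repeating this, we obtain
\[
V=V_1\otimes\dots\otimes V_s,
\]
where each $V_j$ is primitive of dimension greater than one, and every nontrivial normal subgroup of the image of $G$ in $\PGL(V_j)$ is irreducible. By Lemma~\ref{lem:inherit}, each partial product is rigid. Let $V_1$ have the largest dimension $k$, and write $t_j$ for the function $t$ on $V_j$.

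Suppose that $k<k_0$. Each $g_i$ is nonscalar on some $V_j$, and $t\leq t_j$. Hence $r\leq2k_0$ by \eqref{eq:z} and \eqref{eq:nonscalar}. By Jordan's theorem, there are only finitely many conjugacy classes of finite primitive projective groups of degree less than $k_0$. So there are boundedly many possibilities for the tuple defining each $V_j$. No two factors are isomorphic, as $V_j\otimes V_j$ is reducible. Thus $\dim V$ is bounded.

We may therefore assume that $k\geq k_0$, so $V_1$ is of symmetric or Euclidean type. Let $j>1$. Subtracting \eqref{eq:z} for $V_1$ from \eqref{eq:z} for $V_1\otimes V_j$ gives
\begin{equation}\label{eq:difference}
\sum_i\E_{g_i}[t_1(1-t_j)]<2/k^2.
\end{equation}

Let $V_1$ be of symmetric type. For all but two values of $i$, we have $t_1\geq(1-2/k)^2\geq1/2$ on $\langle g_i\rangle$. By \eqref{eq:nonscalar} and \eqref{eq:difference}, these $g_i$ are scalar on $V_j$. So $G$ has cyclic image in $\PGL(V_j)$, which is impossible. Hence $s=1$.

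Let $V_1$ be of Euclidean type, and let $\nu_i\leq6$ be the projective order of $g_i$ on $V_1$. If $g_i^{\nu_i}$ were not scalar on $V_j$, then the $i$th term of \eqref{eq:difference} would be at least $1/(6k)>2/k^2$. So $g_i$ has order $\nu_i$ in $G$ for every $i$, and $V$ is of Euclidean type.
\end{proof}

\begin{proof}[{\bf Proof of Corollary~\ref{cor:primitive}}]
By Theorem~\ref{thm:primitive}, the rank $n$ is bounded. We have $r\leq2n$, and Jordan's theorem leaves finitely many possibilities for the projective monodromy group.
\end{proof}

The next lemma deals with systems of Euclidean type.

\begin{lemma}\label{lem:euclidean}
A rigid system $V$ of Euclidean type has finite projective monodromy. If $g_i^N=1$ for all $i$, then its rank is at most $3N$.
\end{lemma}

\begin{proof}
The group of the signature is $\Lambda\rtimes R_d$, where $\Lambda\cong\Z^2$ and $d\in\{2,3,4,6\}$. Let $\pi\colon E\to\PP^1$ be the cyclic cover of degree $d$ by the elliptic curve with fundamental group $\Lambda$. All local monodromies of $\pi^*V$ are scalar. By Clifford theory for a cyclic quotient, $\pi^*V$ is the direct sum of the distinct conjugates $U_1,\dots,U_s$ of an irreducible system.

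Suppose that $s=d$, so that $V=\pi_*U_1$. For every character $\psi$ of $\Lambda$, the system $\pi_*(U_1\otimes\psi)$ has the same local monodromies as $V$, so it is isomorphic to $V$. Thus $U_1\otimes\psi$ is one of the $U_j$. Taking determinants shows that only finitely many $\psi$ have this property, a contradiction. Hence some $1\neq\rho\in R_d$ fixes every $U_j$, and $s\leq3$.

The $\Lambda$-module $\End V$ is semisimple. If $\psi$ occurs in it, then $U_j\cong U_i\otimes\psi$ for some $i$ and $j$. Applying $\rho$ and taking determinants, we see that $\psi^\rho\psi^{-1}$ has finite order. Since $(\rho-1)\Lambda$ has finite index in $\Lambda$, the character $\psi$ also has finite order. So $\Lambda$ has finite image in $\PGL(V)$, which proves the first statement.

Modulo scalars, the monodromy group of $U_j$ is generated by two matrices whose commutator is a product of local monodromies. This commutator is a scalar, and its order is $\dim U_j$ by irreducibility. If $g_i^N=1$ for all $i$, then $\dim U_j$ therefore divides $N$, and the rank of $V$ is at most $3N$.
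\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:main}}]
The systems in (i) and (ii) have finite monodromy. By Lemma~\ref{lem:euclidean}, a rigid system in (iii) has a twist with finite monodromy.

For the converse, take a sequence of rigid systems $V$ with finite monodromy and with $n\to\infty$, none of which is equivalent to a system in the list. Write $V=\Ind_H^GU$ with $U$ primitive, and use the notation of Section~\ref{ss:induced}. By Theorem~\ref{thm:primitive}, we may assume that $m\geq2$. We may also assume that either $k\to\infty$ or $k$ is constant.

\medskip\noindent\emph{Case 1: $k\to\infty$.}
By Theorem~\ref{thm:primitive}, $U$ is of Euclidean or symmetric type. In the Euclidean case, call every point $P$ \emph{balanced}, and let $\nu_P$ be the projective order of $h_P$. In the symmetric case, let $P_0,P_\infty,P_1$ be as in Proposition~\ref{prop:alt}, call every $P\neq P_0,P_\infty$ \emph{balanced}, and put $\nu_P=1$.

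For each balanced $P$ there is a coset $S$ of $R_{\nu_P}$ with $\|\mu_{h_P}-k\omega_S\|^2\leq2$. This is clear in the symmetric case. In the Euclidean case, take the coset that contains the spectrum of $h_P$. The squared norm is then $Z(h_P)-k^2/\nu_P$, and these numbers have sum $2$ by \eqref{eq:rigid}. Putting $S_P=\{\zeta\mid\zeta^{e_P}\in S\}$, we obtain
\[
|S_P|=e_P\nu_P\qquad\text{and}\qquad\|\mu_P-k\omega_{S_P}\|^2\leq2/e_P.
\]
Suppose that two balanced points above $Q$ have different cosets $S_P$. Then \eqref{eq:two} and \eqref{eq:cosets} give $\Delta(Q)\geq\frac12(k/\sqrt{12}-2\sqrt2)^2$, contrary to Lemma~\ref{lem:variance}. So $S_P$ depends only on $Q$. Let $N_Q$ be its size.

If $U$ is of Euclidean type, it follows that $g_Q$ has projective order $N_Q=e_P\nu_P$. By the Riemann--Hurwitz formula,
\[
m\sum_Q(1-1/N_Q)=2m-2+\sum_P(1-1/\nu_P)=2m.
\]
So $V$ is of Euclidean type, a contradiction.

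Let $U$ be of symmetric type. If a fibre contains neither $P_0$ nor $P_\infty$, then it contributes $m(1-1/N_Q)$ to the total ramification $2m-2$ of $f$. Suppose that a balanced point $P$ lies in the same fibre as $P'\in\{P_0,P_\infty\}$. Since $\|\mu_{P'}\|\leq\sqrt k$ and $\|\mu_P\|\geq(k-1)/\sqrt{e_P}$, it follows from \eqref{eq:two} and Lemma~\ref{lem:variance} that $e_P\geq10$. So such a fibre has at most $m/10$ balanced points.

If $f(P_0)\neq f(P_\infty)$, then the other fibres contribute at most $m/5$ to the ramification, so they are unramified. Hence $f$ is totally ramified at $P_0$ and $P_\infty$. As $S_P$ is constant on fibres, the only other singular point of $V$ is $f(P_1)$, where the local monodromy is a scalar multiple of a pseudo-reflection. So $V$ is equivalent to a system in (i), a contradiction.

If $f(P_0)=f(P_\infty)=Q_0$, then $1\leq\sum_{Q\neq Q_0}(1-1/N_Q)\leq11/10$. So there are exactly two other branch points, both with $N_Q=2$, and the fibre over $Q_0$ is $\{P_0,P_\infty\}$. As in Proposition~\ref{prop:alt}, $e_{P_0}=e_{P_\infty}$. Now \eqref{eq:two} and Lemma~\ref{lem:common} give $\Delta(Q_0)\geq k-2$, another contradiction.

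\medskip\noindent\emph{Case 2: $k$ is constant.}
Let $u$ refer to the action on the $m$ blocks. We have $t\leq u^2$, and $\sum\E_{g_i}[1-u]=2-2/m$ because $Y/H$ has genus zero. So \eqref{eq:z} gives $\sum\E_{g_i}[u-u^2]<2/m$, and Lemma~\ref{lem:perm} applies to those $g_i$ that move a block. Put $\nu_i=1$ for the other nonscalar $g_i$.

There are boundedly many of the latter. Indeed, $U$ has at most $2k$ singular points, and if $g_Q$ acts on two blocks by different scalars, then $\Delta(Q)\geq1$ by \eqref{eq:two}. So after twisting we may assume that $r$ is constant and that every $g_i$ is nonscalar. Write $Q_i$ for the corresponding points and put $I=\{i\mid\nu_i<\infty\}$.

Let $i\in I$. For all but $O(1)$ points $P$ above $Q_i$, we have $e_P=\nu_i$ and $h_P$ is scalar. Applying \eqref{eq:two} to disjoint pairs of points, we see that all but $O(1)$ of these scalars are equal. Multiply $g_i$ by a root of unity so that this common scalar becomes $1$. This does not affect $Z(g_i)$ or $\Delta(Q_i)$. If some $\nu_j$ is infinite, we compensate by rescaling $g_j$, so that the change is a twist of $V$.

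Put $\omega_i=k\omega_{R_{\nu_i}}$. For $i\in I$ and $P$ above $Q_i$, define
\[
D_i=\rk(g_i^{\nu_i}-1),\qquad d_i=\|\mu_{g_i}-m\omega_i\|^2,\qquad c(P)=e_P\|\mu_P-\omega_i\|^2.
\]
Since $\mu_P=\omega_i$ outside $O(1)$ blocks, $D_i$ and $d_i$ are bounded. Expanding the squares gives
\begin{gather}
Z(g_i)=\frac{n^2-2nD_i}{\nu_i}+d_i,\qquad \Delta(Q_i)=\sum_{f(P)=Q_i}c(P)-\frac{d_i}m,\label{eq:expand}\\
d_i\geq D_i^2/\nu_i+D_i.\label{eq:d}
\end{gather}
The two terms in \eqref{eq:d} bound the contributions of the eigenvalues inside and outside $R_{\nu_i}$. Put
\[
w=\sum_{i\in I}D_i/\nu_i\qquad\text{and}\qquad d=\sum_{i\in I}d_i.
\]

If every $\nu_i$ is finite, then \eqref{eq:rigid} and \eqref{eq:expand} give $2nw=d-2$. As $d$ is bounded, $w=0$. Thus $V$ is of Euclidean type, a contradiction.

So, apart from entries $1$, the signature is $(\infty,\infty)$ or $(2,2,\infty)$. We have $w>0$, as otherwise the projective monodromy group would be cyclic or dihedral. Consider a point $P$ above $Q_i$, where $i\in I$, and abbreviate $e=e_P$, $h=h_P$ and $\nu=\nu_i$. A direct calculation gives
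\[
c(P)=\begin{cases}
\|\mu_h-k\omega_{R_1}\|^2+(e/\nu-1)k^2 & \text{if $\nu$ divides $e$,}\\
\|\mu_h-k\omega_{R_2}\|^2+(e-1)k^2/2 & \text{if $\nu=2$ and $e$ is odd.}
\end{cases}
\]
These numbers lie in $\frac12\Z$. By Lemma~\ref{lem:variance} and \eqref{eq:expand}, their sum $c$ over all such $P$ is at most $2$. Moreover,
\begin{equation}\label{eq:exact}
\text{if $k=1$ and $c=2$, then $d=2$.}
\end{equation}
Indeed, in this case $\sum_{i\notin I}\Delta(Q_i)=(d-2)/m\to0$, so this sum vanishes by \eqref{eq:gap}.

Let $w(P)$ be the contribution of the cycle $P$ to $w$. The formula for $c(P)$ shows that every point with $0<c(P)\leq2$ appears in the following table.
\[
\begin{array}{|l|l|l|c|c|}
\hline
\text{conditions} & e & h & c(P) & w(P)\\
\hline
 & \nu & \rk(h-1)=1 & 2 & 1\\
k=1 & 2\nu & h=1 & 1 & 1\\
k=1 & 3\nu & h=1 & 2 & 2\\
k=1,\ \nu=2 & 3 & h=\pm1 & 3/2 & 1\\
\nu=2 & 1 & \rk(h^2-1)=1 & \geq3/2 & 1/2\\
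\nu=2 & 1 & h^2=1 & (\tr h)^2/2 & 0\\
\hline
\end{array}
\]
Since $c\leq2$, we have $w\in\{1/2,1,2\}$. If $w=2$, then $k=1$, $c=2$ and each $D_i/\nu_i$ is an integer. Then $d\geq4$ by \eqref{eq:d}, contrary to \eqref{eq:exact}. So $w\leq1$. If the signature is $(\infty,\infty)$, then $w=1$ and $V$ is equivalent to a system in (i), a contradiction.

Thus we may label and place the points so that $\nu_1=\nu_2=2$, $\nu_3=\infty$ and $(Q_1,Q_2,Q_3)=(2,-2,\infty)$. The sum of $\rk(g-1)$ over the local monodromies $g$ of $\kappa^*V$ at the points of $\C^\times$ is $2w$. Also, either $\kappa^*V$ is irreducible, or $\kappa^*V=\HH\oplus\sigma^*\HH$ and $V=\kappa_*\HH$ for an irreducible system $\HH$.

If $w=1/2$, then $\kappa^*V$ must be irreducible, so it is hypergeometric. It is $\sigma$-invariant, so its local monodromies at $0$ and $\infty$ are conjugate. As $V$ is a constituent of $\kappa_*\kappa^*V$, it appears in (ii), a contradiction.

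Therefore $w=1$, and exactly one point $P$ has $w(P)>0$. We claim that $g_i$ is conjugate to $-g_i$ for $i=1,2$. Suppose not. A cycle of even length, or one with $c(P)=0$, contributes a spectrum that is invariant under $-1$. So there is an odd cycle above $Q_1$ or $Q_2$ with $c(P)>0$. The first row of the table is then excluded, so $k=1$ and every such odd cycle has $c(P)\geq1/2$. The total number of odd cycles of $g_1$ and $g_2$ is even, so the table gives $c=2$. By \eqref{eq:exact}, $d=2$. Now \eqref{eq:d} shows that the point with $w(P)=1$ lies above some $Q_i$ with $\nu_i=1$, and that $d_1=d_2=0$. But then $g_1$ and $g_2$ are involutions of trace zero. This proves the claim.

Let $\epsilon$ be the system of rank one and order two associated with $\kappa$. By the claim, $V\otimes\epsilon$ has the same local monodromies as $V$, so the two are isomorphic by rigidity. Hence $\kappa^*V$ is reducible and $V=\kappa_*\HH$. Since $2w=2$, the system $\HH$ is hypergeometric, of rank $n/2$ and with finite monodromy.

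Let $A_0$ and $A_\infty$ be the spectra of its local monodromies at $0$ and $\infty$. Each has $n/2$ elements, so $Z(g_3)=2n-2|A_0\setminus A_\infty|$. On the other hand, \eqref{eq:rigid} and \eqref{eq:expand} give $Z(g_3)=2n+2-d$. By the claim, $d=2$ if the point with $w(P)=1$ has $\nu=1$, and $d=4$ if it has $\nu=2$. Therefore $|A_0\setminus A_\infty|\leq1$.

By Lemma~\ref{lem:common}, $\HH$ is of type (c) in the theorem of Beukers and Heckman. So $A_0\setminus A_\infty$ is invariant under a nontrivial group of roots of unity, and it must be empty. Thus $V$ appears in (ii). This final contradiction proves the theorem.
\end{proof}

\begin{proof}[{\bf Proof of Corollary~\ref{cor:main}}]
If $n<n_0$, then there are fewer than $2n_0$ singular points. Otherwise Theorem~\ref{thm:main} applies, and each system listed there has at most four. In cases (i) and (ii), some local monodromy has at least $n/2$ distinct eigenvalues, so $n\leq2N$. In case (iii), $n\leq3N$ by Lemma~\ref{lem:euclidean}.
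\end{proof}

\begin{thebibliography}{99}
\footnotesize

\bibitem{Belkale} P.~Belkale, \emph{Rigid local systems and the multiplicative eigenvalue problem}, Ann. of Math. \textbf{195} (2022), 911--995.

\bibitem{BH} F.~Beukers and G.~Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. \textbf{95} (1989), 325--354.

\bibitem{Clifford} A.~H. Clifford, \emph{Representations induced in an invariant subgroup}, Ann. of Math. \textbf{38} (1937), 533--550.

\bibitem{FT} W.~Feit and J.~Tits, \emph{Projective representations of minimum degree of group extensions}, Canad. J. Math. \textbf{30} (1978), 1092--1102.

\bibitem{Gluck1} D.~Gluck, \emph{Character value estimates for non-semisimple elements}, J. Algebra \textbf{155} (1993), 221--237.

\bibitem{Gluck2} D.~Gluck, \emph{Sharper character value estimates for groups of Lie type}, J. Algebra \textbf{174} (1995), 229--266.

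\bibitem{GS} R.~M. Guralnick and J.~Shareshian, \emph{Symmetric and alternating groups as monodromy groups of Riemann surfaces I}, Mem. Amer. Math. Soc. \textbf{189} (2007).

\bibitem{GT} R.~M. Guralnick and J.~G. Thompson, \emph{Finite groups of genus zero}, J. Algebra \textbf{131} (1990), 303--341.

\bibitem{Haraoka} Y.~Haraoka, \emph{Finite monodromy of Pochhammer equation}, Ann. Inst. Fourier \textbf{44} (1994), 767--810.

\bibitem{HL} S.~Harper and M.~W. Liebeck, \emph{Representations of extensions of simple groups}, arXiv preprint, 2024.

\bibitem{Katz} N.~M. Katz, \emph{Rigid Local Systems}, Ann. of Math. Stud. 139, Princeton University Press, 1996.

\bibitem{LT} M.~Larsen and P.~H. Tiep, \emph{Uniform character bounds for finite classical groups}, Ann. of Math. \textbf{200} (2024), 1--70.

\bibitem{LP} M.~W. Liebeck and L.~Pyber, \emph{Upper bounds for the number of conjugacy classes of a finite group}, J. Algebra \textbf{198} (1997), 538--562.

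\bibitem{Macdonald} I.~G. Macdonald, \emph{Symmetric Functions and Hall Polynomials}, 2nd ed., Oxford University Press, 1995.

\bibitem{NZ} D.~Neftin and M.~E. Zieve, \emph{Monodromy groups of indecomposable coverings of bounded genus}, arXiv preprint, 2024.

\bibitem{RRV} D.~Radchenko and F.~Rodriguez Villegas, \emph{Goursat rigid local systems of rank four}, arXiv preprint, 2018.

\bibitem{Schwarz} H.~A. Schwarz, \emph{Ueber diejenigen F\"alle, in welchen die Gaussische hypergeometrische Reihe eine algebraische Function ihres vierten Elementes darstellt}, J. Reine Angew. Math. \textbf{75} (1873), 292--335.

\bibitem{Scott} L.~L. Scott, \emph{Matrices and cohomology}, Ann. of Math. \textbf{105} (1977), 473--492.

\end{thebibliography}

\end{document}
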